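\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\CP{{\mathcal{P}}}
\def\CS{{\mathcal{S}}}
\def\BF{{\mathbf{F}}}
\def\BN{{\mathbf{N}}}
\def\BZ{{\mathbf{Z}}}
\def\Gg{{\mathfrak{g}}}
\def\GS{{\mathfrak{S}}}
\def\eps{\varepsilon}
\def\Ext{\operatorname{Ext}\nolimits}
\def\Tor{\operatorname{Tor}\nolimits}
\def\GL{\operatorname{GL}\nolimits}
\def\gr{\operatorname{gr}\nolimits}
\def\hgt{\operatorname{ht}\nolimits}
\def\wt{\operatorname{wt}\nolimits}
\def\bd{{\bar d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Ranks of free actions on products of odd spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the rank conjecture for products of $n$ odd-dimensional spheres at
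all primes $p>2n(n+1)$: if $(\BZ/p)^r$ acts freely on such a product, then
$r\le n$. The dimensions of the spheres are arbitrary. When they take
$\ell$ distinct values, the condition $p>2\ell(n+1)$ suffices. The proof
applies to spaces whose mod $p$ cohomology is an exterior algebra on odd
generators and, for an arbitrary action, it provides a stabilizer of rank
at least $r-n$. It uses a resolution of the exterior algebra, as an
$E_\infty$-algebra, by tilting modules for the general linear group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Smith showed in 1944 that $(\BZ/p)^2$ cannot act freely on a sphere
\cite{Sm}. Conner \cite{Co} and Heller \cite{He} then excluded free actions
of $(\BZ/p)^3$ on a product of two spheres. This led to the rank
conjecture, which predicts that $r\le n$ whenever $(\BZ/p)^r$ acts freely on
a product $X$ of $n$ spheres.

For $p=2$, the conjecture has recently been proved by VandeBogert \cite{VB}.
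For $p$ odd, the general results in the literature restrict the dimensions
of the spheres. The case of equal dimensions is due to Carlsson \cite{Ca}
when the action on homology is trivial, and to Adem and Browder \cite{AdBr}
without that assumption. Okutan and Yal\c{c}{\i}n \cite{OkYa} allow
dimensions that are large compared with their differences. The work closest
to ours is that of Hanke \cite{Ha}, who bounds $r$ by the number of
odd-dimensional factors when $p>3\dim X$. For arbitrary dimensions, an
inequality of VandeBogert and Walker announced in \cite{VB} gives
$r\le n(p-1)/\log_2p$.

\medskip
We show that the conjecture holds for products of $n$ odd-dimensional
spheres, of any dimensions, as soon as $p>2n(n+1)$. More precisely, it holds
for $p>2\ell(n+1)$, where $\ell$ is the number of distinct dimensions
(Theorem \ref{spheres}). Only the cohomology ring of $X$ is used, so the
method applies as well to Lie groups and to complex and quaternionic Stiefel
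manifolds. We do not obtain the whole conjecture: the smaller odd primes and
the even-dimensional factors are not covered (cf.\ Remarks \ref{small} and
\ref{even}).

\medskip
The model for the proof is the argument of Allday and Halperin \cite{AlHa}
for torus actions, which Hanke carried over to $(\BZ/p)^r$ by means of tame
homotopy theory. In a commutative model for the Borel construction, the
boundaries of the $n$ generators of $H^*(X)$ have constant terms
$f_1,\ldots,f_n$, which are polynomials in $r$ variables. A common zero
defines an augmentation of the model. If the action is free, then the origin
is the only common zero, and $r\le n$ by Krull's Theorem.

In characteristic $p$, cochains form only an $E_\infty$-algebra. A model has
infinitely many further generators, which account for power operations, and
their boundaries have constant terms too. We show that those constant terms
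can be ignored. Given a common zero of the $f_j$'s, we put a filtration on
the model, with rational indices called weights, for which $H^*(X)$ lies in
weights $\ge0$ and all the further generators lie in weights $<-1$. The
weights are not determined by the dimensions of the spheres. They come from
a lower central series, whose length is at most $\ell+1$.

That series depends on the chosen zero, whereas the polynomials $f_j$ have to
be defined beforehand. So, the model has to be built by formulas that are
invariant under $\GL_n$. Tilting modules make this possible, and Parker's
computation of the good filtration dimension of Schur algebras \cite{Pa}
measures the cost. The two factors $\ell$ and $n+1$ in the bound on $p$ come
from these two steps.

\medskip
In \S\ref{secres}, we construct the invariant resolution of an exterior
algebra (Proposition \ref{resolution}). In \S\ref{secmodel}, we deform it
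into a model for equivariant cochains, following the method of Halperin and
Stasheff \cite{HaSt}, and we define the polynomials $f_j$. The weights are
constructed in \S\ref{secweights}, the main point being Lemma
\ref{heightbound}. The consequences for group actions are drawn in
\S\ref{secappl}.

\section{Notation and conventions}
\label{secnot}
Let $p$ be an odd prime and $k$ an algebraic closure of $\BF_p$. Cochains,
cohomology and tensor products are taken over $k$, unless stated otherwise.
Complexes are graded by $\BZ$ or by $\BZ/2$, and signs depend only on
parities.

\smallskip
Let $\CS$ be the sequence operad of McClure and Smith \cite{McSm}, with
coefficients in $k$. It is an $E_\infty$-operad that acts naturally on
normalized cochains $N^*(-)$. We put $\CP(q)=\CS(q)\otimes\CS(q)$. The
operad $\CP$ acts on the tensor product of two normalized cochain complexes.
We have $\CP(0)=\CP(1)=k$, and $\CP(q)$ is a resolution of $k$ by finitely
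generated free $k\GS_q$-modules. The homological degree of an operation is
called its {\em depth}.

An {\em algebra} is a $\CP$-algebra. Graded commutative algebras are
examples. The free algebra on $C$ is
$\CP\langle C\rangle=\bigoplus_{q\ge0}\CP(q)\otimes_{\GS_q}C^{\otimes q}$.
A {\em cell algebra} is a free algebra with a differential for which $C$ has
a well-ordered basis, the boundary of each basis vector lying in the
subalgebra generated by the earlier ones. Homogeneous elements of $C$ are
called cells.

We need two standard facts, which say that homotopy pushouts of
$E_\infty$-algebras are derived tensor products (cf.\ \cite[\S 3]{Ma}).
\begin{itemize}
\item[(A1)] If $B$ and $B'$ are cell algebras, then the product map
$H(B)\otimes H(B')\to H(B\amalg B')$ is an isomorphism.
\item[(A2)] If $B$ is an augmented cell algebra and $B'$ is obtained from $B$
by attaching cells, then there is a spectral sequence
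$\Tor^{H(B)}(H(B'),k)\Rightarrow H(B'\amalg_Bk)$.
\end{itemize}

\smallskip
Let $(M,\bd)$ be a complex and $H$ a complex with zero differential. A
{\em contraction} of $M$ onto $H$ consists of morphisms of complexes
$\pi:M\to H$ and $\iota:H\to M$, and of a homotopy $h$, such that
$$\pi\iota=1,\qquad 1-\iota\pi=\bd h+h\bd,\qquad h^2=0,\qquad h\iota=0,
\qquad \pi h=0.$$
Let $\bd+\delta$ be another differential on $M$, with $h\delta$ locally
nilpotent. The perturbation lemma (cf.\ \cite{Cr}) asserts that
\begin{equation}
\label{perturbation}
\pi'(\bd+\delta)=d'\pi',\quad\text{where }\pi'=\pi(1+\delta h)^{-1}
\text{ and }d'=\pi\delta(1+h\delta)^{-1}\iota.
\end{equation}

\section{Resolutions}
\label{secres}

\subsection{Depth of cells}
\subsubsection{}
In this section, complexes carry two $\BN$-gradings, the {\em length} and
the {\em depth}. The differential preserves the length and lowers the depth
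by $1$. Operations have length $0$ and cells have positive length. In
particular, a cell algebra $B=\CP\langle C\rangle$ is augmented. We denote by
$QB$ the space $C$ with the linear part of the differential.

\begin{lemma}
\label{hurewicz}
Let $B$ be a cell algebra and $c>0$. Assume that, for all $m\ge1$, the part
of length $m$ of $H(B)$ lies in depths $\ge cm$. Then, the same holds for
$H(QB)$. In particular, if $H(B)=k$, then $QB$ is acyclic.
\end{lemma}

\begin{proof}
We proceed by induction on $m$. In length $m$, the kernel of $B\to QB$ has a
finite filtration whose quotients are the parts of length $m$ of the
complexes $\CP(q)\otimes_{\GS_q}(QB)^{\otimes q}$, for $q\ge2$. These
involve $QB$ only in lengths $<m$. Since $\CP(q)$ consists of free modules in
depths $\ge0$, their homology lies in depths $\ge cm$. So, $H(B)\to H(QB)$ is
onto in length $m$ and depths $<cm$.
\end{proof}

Let $V$ be a finite dimensional odd vector space and $y$ an even variable,
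both of length $1$ and depth $0$.

\begin{lemma}
\label{depth}
Let $B$ be a cell algebra with $H(B)=\Lambda(V)$ (resp. $H(B)=k[y]$). Then,
the part of length $m$ of $H(QB)$ lies in depths $\ge m-1$ (resp.
$\ge 2m-2$).
\end{lemma}

\begin{proof}
By attaching cells to $B$, one length at a time, we obtain $B'$ with
$H(B')=k$. Put $\Sigma B=B'\amalg_Bk$. This is a cell algebra and
$Q\Sigma B=QB'/QB$. By Lemma \ref{hurewicz}, $H(Q\Sigma B)$ is $H(QB)$ with
depths raised by $1$.

The part of length $m$ of $\Tor^{\Lambda(V)}(k,k)$ has depth $m$. By (A2),
the same is true for $H(\Sigma B)$, and Lemma \ref{hurewicz} with $c=1$
gives the first case.

In the second case, (A2) shows that $H(\Sigma B)$ is spanned by $1$ and by a
class of length $1$ and depth $1$. A second application of (A2) shows that
the part of length $m$ of $H(\Sigma^2B)$ has depth $2m$. We conclude by Lemma
\ref{hurewicz} with $c=2$.
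\end{proof}

\subsubsection{}
\label{construction}
Let $L$ be $\Lambda(V)$ or $k[y]$. We construct resolutions $\pi:B\to L$ by
induction on the length, starting from the free algebra on $V$ or on $y$.

Assume that $B$ has cells of length $<m$ only and that $\pi$ is a
quasi-isomorphism in lengths $<m$, where $m\ge2$. The map $\pi$ is onto. Let
$T$ be its kernel in length $m$ and let $Z$ be a subcomplex of $T$ such that
$Z\to T$ is a quasi-isomorphism. We attach a copy $\sigma Z$ of $Z$, with
depths raised by $1$, and we put $\bd(\sigma z)=z-\sigma\bd z$ and
$\pi(\sigma z)=0$. In length $m$, this replaces $B$ by the cone of $Z\to B$.
So, $\pi$ is now a quasi-isomorphism in lengths $\le m$.

For $m<p$, the order of $\GS_m$ is invertible in $k$, hence $T$ is acyclic.
We take $Z=0$ in that range.

\begin{lemma}
\label{kernel}
The homology of $T$ lies in depths $\ge m-2$ if $L=\Lambda(V)$ and in depths
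$\ge 2m-3$ if $L=k[y]$.
\end{lemma}

\begin{proof}
Choose $Z$ with zero differential and complete the construction in any way.
In length $m$, the space $H(QB)$ is then $H(T)$ with depths raised by $1$.
Now use Lemma \ref{depth}.
\end{proof}

\subsection{Tilting modules}
Assume $n=\dim V<p$. We consider finite dimensional polynomial
representations of $\GL(V)$. Such a module is {\em tilting} if it has a Weyl
filtration and a good filtration. We put $g(m)=(n-1)\lfloor m/p\rfloor$.
In the following statements, $\Ext$ is taken among polynomial
representations of degree $m$.
\begin{itemize}
\item[(T1)] The modules $\Lambda^m(V)$ are tilting. Tensor products, direct
sums and direct summands of tilting modules are tilting.
\item[(T2)] The kernel of a surjection between modules with a Weyl filtration
has a Weyl filtration.
\item[(T3)] If $N$ has a good filtration, then $\Ext^j(\Delta,N)=0$ for
$j>0$ and $\Delta$ a Weyl module. Conversely, the vanishing for $j=1$ and all
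$\Delta$ implies that $N$ has a good filtration.
\item[(T4)] We have $\Ext^j(\Delta,N)=0$ for $j>g(m)$, for every Weyl module
$\Delta$ and every $N$.
\end{itemize}
For (T1)--(T3), see \cite[II.4, II.A and II.E]{Ja}. Statement (T4) is
Parker's Theorem that the Schur algebra $S(n,m)$ has good filtration
dimension $g(m)$ when $p>n$ \cite{Pa}.

\begin{lemma}
\label{cycles}
Let $\cdots\to T_1\to T_0\to T_{-1}\to0$ be a complex of tilting modules of
degree $m$ that is exact at $T_i$ for $i<e$. Then,
$Z_i=\ker(T_i\to T_{i-1})$ is tilting for $i\le e-g(m)$.
\end{lemma}

\begin{proof}
We have exact sequences $0\to Z_{i+1}\to T_{i+1}\to Z_i\to0$ for $i<e$. By
(T2), $Z_i$ has a Weyl filtration for $i\le e$. For $i\le e-g(m)$, we obtain
from (T3) and (T4)
$$\Ext^1(\Delta,Z_i)\simeq\Ext^{1+g(m)}(\Delta,Z_{i+g(m)})=0.$$
So, $Z_i$ has a good filtration.
\end{proof}

\subsection{An invariant resolution}
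Let $S$ be an odd vector space with basis $s_1,\ldots,s_r$ and let $Y$ be an
even vector space with basis $y_1,\ldots,y_r$. We put
$$U=S\oplus V\quad\text{and}\quad H=\Lambda(U)\otimes k[y_1,\ldots,y_r].$$
There are now three lengths, in $V$, in $S$ and in $Y$. The group $\GL(V)$
acts trivially on $S$ and $Y$.

\begin{prop}
\label{resolution}
Assume $n<p$. There is a cell algebra $(M,\bd)$ with an action of $\GL(V)$
and an equivariant morphism of algebras $\pi:M\to H$, both compatible with
the three lengths, with the following properties.
\begin{itemize}
\item[(i)] The space of cells is
$C=U\oplus Y\oplus J_V\oplus J_S\oplus J_Y$. A cell of $J_V$ (resp. $J_S$,
$J_Y$) has length $m\ge p$ in $V$ (resp. $S$, $Y$), its other lengths are
zero, and its depth is at least $m-1-g(m)$ (resp. $m-1$, $2m-2$).
\item[(ii)] The part of $M$ of length $m$ in $V$ is a sum of polynomial
representations of degree $m$.
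\item[(iii)] The map $\pi$ is part of a contraction $(\pi,\iota,h)$ that
commutes with $\GL(V)$ and preserves the three lengths. The image of $\iota$
has depth $0$ and $h$ raises the depth by $1$.
\end{itemize}
\end{prop}

\begin{proof}
We resolve $\Lambda(S)$ and the $k[y_j]$'s as in \S\ref{construction},
choosing at each step a subcomplex $Z$ with zero differential. Lemma
\ref{kernel} gives the bounds for $J_S$ and $J_Y$.

For $\Lambda(V)$, we arrange that the cells of a given length and depth form
a tilting module. Assume this has been done in lengths $<m$, where $m\ge p$.
Since $\CP(q)$ is free of finite rank over $k\GS_q$ in each depth, it follows
from (T1) that the part of length $m$ of $B$ is a complex
$\cdots\to T_1\to T_0$ of tilting modules. We augment it by
$T_{-1}=\Lambda^m(V)$. By Lemma \ref{kernel}, the result is exact at $T_i$
for $i<m-2$. Put $i_0=m-2-g(m)$; we have $i_0\ge0$ since $m\ge p>n$. By Lemma
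\ref{cycles},
$$Z=(\cdots\to T_{i_0+2}\to T_{i_0+1}\to Z_{i_0}\to0)$$
is a complex of tilting modules. Its inclusion in the kernel of $\pi$ in
length $m$ is a quasi-isomorphism. We attach $\sigma Z$, which lies in depths
$\ge m-1-g(m)$.

Let $M$ be the coproduct of these resolutions. By (A1), $\pi:M\to H$ is a
quasi-isomorphism. Fix the three lengths. Then, $M\to H$ becomes an exact
complex of tilting modules. All its modules of cycles are tilting (Lemma
\ref{cycles}), so it splits by (T3). A splitting provides $\iota$ and $h$.
\end{proof}

\section{Models for equivariant cochains}
\label{secmodel}

\subsection{A multiplicative filtration}
\subsubsection{}
\label{layers}
Let $E=(\BZ/p)^r$ act on a space $X$. We assume that $H^*(X)$ is an exterior
algebra on $n$ generators of odd degree.

\begin{defi}
The action has {\em $\ell$ layers} if we can write $H^*(X)=\Lambda(V)$ with
$V=V_1\oplus\cdots\oplus V_\ell$, where $V_t\subset H^{d_t}(X)$ and
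$d_1\le\cdots\le d_\ell$, in such a way that
$(e-1)V_t\subset\Lambda(V_1\oplus\cdots\oplus V_{t-1})$ for all $e\in E$ and
all $t$.
\end{defi}

Since $E$ is a $p$-group, it acts unipotently on the space of
indecomposables of $H^*(X)$. So, there is always such a decomposition with
$\ell=n$. If the action on the indecomposables is trivial, then we can take
for $\ell$ the number of distinct degrees of generators.

We fix a decomposition into layers. We put
$V_{\le t}=V_1\oplus\cdots\oplus V_t$ and $U_{\le t}=S\oplus V_{\le t}$. We
write $H^*(E)=\Lambda(S)\otimes k[y_1,\ldots,y_r]$, with $s_j$ in degree $1$
and $y_j$ in degree $2$.

\subsubsection{}
\label{gamma}
Let $\Gamma=\BN^3$, with the lexicographic order. This is a well-ordered
monoid. We grade $H$ by $\Gamma$ as follows:
$$\gamma(s_j)=(0,0,1),\qquad\gamma(y_j)=(0,0,2),\qquad
\gamma(V_t)=\gamma_t:=(d_t,(n+1)^t,d_t).$$
Note that $\gamma_1<\cdots<\gamma_\ell$.

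Let $W$ be the standard contractible free simplicial $E$-set and let
$$A=\bigl(N^*(W)\otimes N^*(X)\bigr)^E.$$
This is an algebra, with cohomology $H_E^*(X)$. Given an increasing
filtration $(F_\gamma A)_{\gamma\in\Gamma}$, we put
$F_{<\gamma}A=\bigcup_{\gamma'<\gamma}F_{\gamma'}A$ and
$\gr A=\bigoplus_\gamma F_\gamma A/F_{<\gamma}A$. The filtration is
{\em multiplicative} if it consists of subcomplexes and if every operation
of $\CP$ adds filtration indices.

\begin{lemma}
\label{filtration}
There is an exhaustive multiplicative filtration of $A$ indexed by $\Gamma$
and a surjective quasi-isomorphism of $\Gamma$-graded algebras
$\rho:\gr A\to H$.
\end{lemma}

\begin{proof}
Give $V_t$ the index $(n+1)^t$ and let $H^*(X)_{\le w}$ be the span of the
monomials of total index $\le w$. A monomial in $V_{\le t-1}$ has index
$<(n+1)^t$. So, $E$ preserves this filtration and acts trivially on the
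associated graded algebra, which is $\Lambda(V)$.

Let $F_{j,w}N^*(X)$ be spanned by the cochains of degree $<j$ and by the
cocycles of degree $j$ whose class is in $H^j(X)_{\le w}$. An operation
applied to cochains of degrees $\le j_1,\ldots,\le j_q$ has degree
$\le\sum j_i$. Equality requires the operation to have depth $0$ and each
cochain to have the maximal degree. On cocycles, an operation of depth $0$
induces a multiple of the cup product. So, the filtration is multiplicative,
for the lexicographic order on $\BN^2$. Its quotient of index $(j,w)$ has
cohomology $\gr_wH^j(X)$.

The terms of $N^*(W)$ are free $kE$-modules of finite rank. So, we obtain an
exhaustive multiplicative filtration
$F_{j,w}A=(N^*(W)\otimes F_{j,w}N^*(X))^E$, and its associated graded algebra
has cohomology $H^*(E)\otimes\Lambda(V)=H$.

Finally, let $F_{(j,w,d)}A$ be the inverse image in $F_{j,w}A$ of the
truncation $\tau^{\le d}(\gr_{j,w}A)$. This is multiplicative, by the same
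argument. The quotient of index $\gamma=(j,w,d)$ is concentrated in degrees
$d-1$ and $d$, and its cohomology is $H_\gamma$, in degree $d$. We define
$\rho$ to be zero in degree $d-1$ and to be the passage to cohomology in
degree $d$. The comparison of degrees above shows that $\rho$ commutes with
all operations.
\end{proof}

\subsection{Deformation of the resolution}
\subsubsection{}
Assume $n<p$ and let $M=\CP\langle C\rangle$ be as in Proposition
\ref{resolution}. The torus of $\GL(V)$ that acts by a scalar on each layer
refines the length in $V$ to lengths in $V_1,\ldots,V_\ell$. So, the formulas
of \S\ref{gamma} define a $\Gamma$-grading of $M$, which is preserved by
$\bd$, $\pi$, $\iota$ and $h$. An element of $M_\gamma$ is given as
cohomological degree the last coordinate of $\gamma$ minus its depth.

Let $R=k[a_1,\ldots,a_r]$, with the $a_j$'s in cohomological degree $2$ and
in $\Gamma$-degree $0$. We put $M_R=M\otimes R$ and $A_R=A\otimes R$, and we
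extend all maps $R$-linearly. Let $\hat s_j$ and $\hat y_j$ be cocycles of
$N^*(W)^E\subset A$ that represent $s_j$ and $y_j$.

\begin{prop}
\label{model}
There is an $R$-linear derivation $\delta$ of $M_R$ of degree $1$, such that
$d=\bd+\delta$ is a differential, and an $R$-linear quasi-isomorphism of
algebras $\psi:(M_R,d)\to A_R$, with the following properties.
\begin{itemize}
\item[(i)] $\delta(M_\gamma)\subset M_{<\gamma}\otimes R$ for all $\gamma$.
\item[(ii)] $\delta$ vanishes on $S\oplus Y$ and $\psi(y_j)=\hat y_j-a_j$.
\item[(iii)] Let $\varphi:C\to H\otimes R$ be the restriction of
$\pi\delta$. For all $x\in C$, we have
\begin{equation}
\label{recursion}
(1+h\delta)\,\delta x=\iota\varphi(x)-h\delta\bd x.
\end{equation}
\end{itemize}
\end{prop}

Since $\Gamma$ is well-ordered, (i) implies that $h\delta$ and $\delta h$ are
locally nilpotent. So, (\ref{recursion}) determines $\delta$ from $\varphi$.

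\begin{proof}
We define $\delta$ and $\psi$ on a homogeneous basis of $C$, by induction on
$\gamma$ and then on the depth. We require $\psi$ to be filtered, with
$\rho\circ\gr\psi=\pi$. On $S\oplus Y$, we use (ii) and we put
$\psi(s_j)=\hat s_j$; then (\ref{recursion}) is trivial.

Let $x\in C_\gamma$ be another basis vector. Both $\bd x$ and $M_{<\gamma}$
lie in the subalgebra generated by the earlier cells. The map
$\psi:M_{<\gamma}\otimes R\to F_{<\gamma}A_R$ is a quasi-isomorphism, since
it is so on each graded piece and $\Gamma$ is well-ordered.

We have $d\bd x=\delta\bd x\in M_{<\gamma}\otimes R$ and $\pi\bd x=0$. So,
the image of $\psi(\bd x)$ in $\gr_\gamma A_R$ is a cycle of the acyclic
complex $\ker\rho$. Consequently, there is $b\in F_\gamma A_R$ with
$$\psi(\bd x)-db\in F_{<\gamma}A_R.$$
After adding to $b$ a lift of a cycle of $\gr_\gamma A_R$, we can assume that
$\rho$ sends the class of $b$ to $\pi(x)$. The elements $d\bd x$ and
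$\psi(\bd x)-db$ define a cycle in the cone of the quasi-isomorphism above.
So, there are $z\in M_{<\gamma}\otimes R$ and $b'\in F_{<\gamma}A_R$ with
$$d(\bd x+z)=0\quad\text{and}\quad\psi(\bd x+z)=d(b+b').$$

Let $w=-(1+h\delta)^{-1}hz$. This lies in the image of $h$, hence $h\bd w=w$
and $h(z+dw)=hz+(1+h\delta)w=0$. We replace $z$ by $z+dw$ and $b'$ by
$b'+\psi(w)$, so that now $hz=0$. We put $\delta x=z$ and $\psi(x)=b+b'$.
Since $\bd z=-\delta\bd x-\delta z$, we have
$$z=\iota\pi z+h\bd z=\iota\varphi(x)-h\delta\bd x-h\delta z,$$
which is (\ref{recursion}). This completes the induction. The map $\psi$ is a
quasi-isomorphism because $\gr\psi$ is one.
\end{proof}

\subsubsection{}
\label{polynomials}
Let $\eps_0:H\to k$ be the augmentation and let $v_1,\ldots,v_n$ be a basis
of $V$ made of homogeneous classes. We put
$$f_j=\eps_0\varphi(v_j)\in R.$$
This is a homogeneous polynomial of degree $(\deg v_j+1)/2>0$ in
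$a_1,\ldots,a_r$. It may be zero.

\section{Weights}
\label{secweights}
We keep the setting of \S\ref{secmodel} and we assume
$$n\ge2\quad\text{and}\quad p>2\ell(n+1).$$
We put $\eta=1/(2\ell)$, so that $p\eta>n+1$.

Let $a\in k^r$ be a common zero of $f_1,\ldots,f_n$. We specialize $M_R$ at
$a$. We obtain a $\BZ/2$-graded algebra $(M,d=\bd+\delta)$ and a map
$\varphi:C\to H$. Formula (\ref{recursion}) still holds, and $\varphi(v)$ has
no constant term for $v\in V$. The aim of this section is to construct a
linear form on $M$ that vanishes on boundaries and sends $1$ to $1$.

\subsection{Marked bases}
\subsubsection{}
A {\em marked basis} is a basis of $V$ that contains a basis of each
$V_{\le t}$, together with a {\em height} $\hgt(v)\in\{1,\ldots,\ell+1\}$ for
each basis vector $v$. We put $\hgt(s_j)=1$ and we extend the height
additively to monomials of $\Lambda(U)$.

Given a marked basis, we replace $V_t$ by the span of the basis vectors that
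lie in $V_{\le t}$ and not in $V_{\le t-1}$. This conjugates the
$\Gamma$-gradings of $M$ and $H$ by an element of the unipotent radical of
the stabilizer of the flag $(V_{\le t})_t$. The root subgroups of that
radical change $\Gamma$-degrees by non-negative multiples of elements
$\gamma_{t'}-\gamma_t<0$. So, the subspaces $M_{\le\gamma}$ and $M_{<\gamma}$
do not change, and $\delta$ still lowers the $\Gamma$-degree. The maps $\bd$,
$\pi$, $\iota$ and $h$ preserve the new grading, since they commute with
$\GL(V)$. From now on, we use the new layers and the new grading.

\subsubsection{}
We define the {\em weights} of the basis vectors $u$ of $U$ and of the
$y_j$'s by
$$\wt(u)=1-\eta\hgt(u)\quad\text{and}\quad\wt(y_j)=2-\eta.$$
They are all $\ge0$. The diagonal torus of the marked basis refines the
length in $V$ to a length $m_v$ for each basis vector $v$. An element of $M$
with lengths $(m_v)_v$, $m_S$, $m_Y$ and with depth $i$ is given the weight
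$$\sum_vm_v\wt(v)+m_S(1-\eta)+m_Y(2-\eta)-i.$$
This grading is compatible with the $\Gamma$-grading. The same formula grades
$H$, by non-negative numbers. By Proposition \ref{resolution} (iii), the maps
$\pi$ and $\iota$ preserve weights and $h$ lowers them by $1$. The
differential $\bd$ raises them by $1$. We say that an element has weight
$\ge w$ if all its homogeneous components do, and we use similar language
for heights.

\begin{lemma}
\label{negative}
The cells of $J_V\oplus J_S\oplus J_Y$ have weight $<-1$.
\end{lemma}

\begin{proof}
Consider a cell of length $m\ge p$. If it is in $J_V$, then its weight is at
most
$$m(1-\eta)-\bigl(m-1-g(m)\bigr)\le1-\frac mp\,(p\eta-n+1)<-1.$$
If it is in $J_S$, then its weight is at most $1-m\eta<-n$. If it is in
$J_Y$, then its weight is at most $2-m\eta<1-n\le-1$.
\end{proof}

\subsection{Admissible bases}
\subsubsection{}
Let $v\in V_t$. The element $\varphi(v)$ is even and lies in
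$H_{<\gamma_t}$, so it involves only $U_{\le t-1}$ and $Y$. We denote by
$\varphi_2(v)$ its component in $\Lambda^2(U)$. Every other monomial of
$\varphi(v)$ has at least four odd factors or is divisible by some $y_j$.
This defines a linear map $\varphi_2:U\to\Lambda^2(U)$, which vanishes on
$S$.

\begin{defi}
Let $0\le t\le\ell$. A marked basis is {\em $t$-admissible} if
\begin{itemize}
\item[(a)] for $t'\le t$, the basis vectors in $V_{t'}$ have height
$\le t'+1$;
\item[(b)] for all $c\ge1$ and all $u\in U_{\le t}$, the element $u$ has
height $\le c$ if and only if $\varphi_2(u)$ has height $\le c$.
\end{itemize}
\end{defi}

Every marked basis is $0$-admissible. Let us fix a $t$-admissible basis.
Given a basis vector $u$ of $U_{\le t}$, we denote by $\partial u$ the
component of $\varphi_2(u)$ of height $\hgt(u)$. We extend $\partial$ to a
derivation of $\Lambda(U_{\le t})$. By (b), $\partial$ is injective on the
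part of $U_{\le t}$ of height $c$, for every $c\ge2$.

We put $M'=M_{<\gamma_{t+1}}$ if $t<\ell$ and $M'=M$ if $t=\ell$. We define
the {\em size} of an element of $M$ or $H$ as its length in $U$ plus twice
its length in $Y$.

\begin{lemma}
\label{filtered}
On $M'$, the map $\delta$ raises weights by at least $1$. Let $\delta_0$ be
its component that raises weights by exactly $1$. Then, $\delta_0$ raises
sizes by at least $1$, and $\pi\delta_0u\in\partial u+Y$ for
$u\in U_{\le t}$.
\end{lemma}

\begin{proof}
Let us first check that $\varphi(x)$ has weight $\ge\wt(x)+1$ for every cell
$x\in M'$, and let us determine its component $\varphi_0(x)$ of weight
$\wt(x)+1$. On $S\oplus Y$, we have $\varphi=0$. On
$J_V\oplus J_S\oplus J_Y$, the inequality is strict by Lemma \ref{negative},
so $\varphi_0=0$.

Let $v$ be a basis vector of $V_{\le t}$. We have
$\wt(v)+1=2-\eta\hgt(v)\le2-\eta$. By (a), the odd factors that occur in
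$\varphi(v)$ have height $\le\ell$, hence weight $\ge1/2$. So, a monomial
with at least four odd factors has weight $\ge2$. A monomial divisible by
$y_j$ has weight $\ge2-\eta$, with equality only for $y_j$ itself. Finally,
a monomial of $\Lambda^2(U)$ of height $c$ has weight $2-\eta c$. The
inequality now follows from (b), and $\varphi_0(v)\in\partial v+Y$. In
particular, $\varphi_0$ raises sizes by $1$.

We prove the statements on weights and sizes for cells $x$, by induction on
$\gamma$ and then on the depth. They pass from a set of cells to the
subalgebra it generates, because $\delta$ is a derivation. Let
$x\in C_\gamma$. By (\ref{recursion}),
$$\delta x=(1+h\delta)^{-1}\bigl(\iota\varphi(x)-h\delta\bd x\bigr),$$
where the inverse is computed on $M_{<\gamma}$. By induction, $h\delta$ does
not lower weights on $M_{<\gamma}$, and $h\delta\bd x$ has weight
$\ge\wt(x)+1$. So, $\delta x$ has weight $\ge\wt(x)+1$ and
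$$\delta_0x=(1+h\delta_0)^{-1}\bigl(\iota\varphi_0(x)-h\delta_0\bd x\bigr).$$
Since $\iota$, $h$ and $\bd$ preserve sizes, this gives the statement on
sizes. The last statement holds because $\pi\delta_0$ restricts to
$\varphi_0$ on cells.
\end{proof}

\subsubsection{}
A quadratic expression in elements of height $\le t+1$ could have height
$2t+2$. The equation $d^2=0$ forces a much smaller bound.

\begin{lemma}
\label{heightbound}
Assume $t<\ell$ and let $v\in V_{t+1}$. Then, $\varphi_2(v)$ has height
$\le t+2$.
\end{lemma}

\begin{proof}
Assume $\varphi_2(v)\not=0$. Let $\omega\in\Lambda^2(U_{\le t})$ be its
non-zero component of largest height, and let $c\ge2$ be that height. The
weight of $\omega$ is $2-c\eta$. As in the proof of Lemma \ref{filtered},
the monomials of $\varphi(v)$ outside $\Lambda^2(U)$ have weight
$\ge2-\eta$. So, $\omega$ is the component of lowest weight of $\varphi(v)$.

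We have $\bd v=0$, hence $dv=(1+h\delta)^{-1}\iota\varphi(v)$. This is a
cycle in $M'$. By Lemma \ref{filtered}, its component of lowest weight is
$$z=(1+h\delta_0)^{-1}\iota\omega=\iota\omega+z_3+z_4+\cdots,$$
where $z_i$ has size $i$, and we have $(\bd+\delta_0)z=0$. We take the part
of size $3$ of that equation and we apply $\pi$. We find that
$\pi\delta_0\iota\omega$ has no component of size $3$. Now, $\iota\omega$ is
a sum of operations of depth $0$ applied to two elements of $U_{\le t}$,
the map $\delta_0$ is a derivation, and $\pi$ is a morphism of algebras. So,
$\pi\delta_0\iota\omega\in\partial\omega+U\otimes Y$. We deduce that
$\partial\omega=0$.

Let $\Gg=\Gg_1\oplus\cdots\oplus\Gg_{t+1}$ be the dual of $U_{\le t}$, graded
by the height, with the alternating bracket dual to $\partial$. We view
$\omega$ as an alternating form on $\Gg$. It vanishes on $\Gg_i\times\Gg_j$
unless $i+j=c$, and the equation $\partial\omega=0$ reads
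$$\omega([\xi,\xi'],\zeta)=\omega(\xi,[\xi',\zeta])-\omega(\xi',[\xi,\zeta]).$$
Suppose $c>t+2$. Then, $\Gg_{c-1}=0$, hence $\omega(\Gg_1,\Gg)=0$. For
$i\ge2$, the injectivity of $\partial$ in height $i$ shows that $\Gg_i$ is
spanned by brackets of elements of smaller degree. By induction on $i$, the
last identity gives $\omega(\Gg_i,\Gg)=0$. So, $\omega=0$, a contradiction.
\end{proof}

\begin{prop}
\label{admissible}
There is an $\ell$-admissible marked basis.
\end{prop}

\begin{proof}
Consider a $t$-admissible basis, with $t<\ell$. For $c\ge1$, let $U^{(c)}$ be
the space of those $u\in U_{\le t+1}$ such that $\varphi_2(u)$ has height
$\le c$. This depends only on the heights in $U_{\le t}$. By (b), the space
$U^{(c)}\cap U_{\le t}$ is spanned by the basis vectors of $U_{\le t}$ of
height $\le c$. By (a), (b) and Lemma \ref{heightbound}, we have
$U^{(t+2)}=U_{\le t+1}$. Note also that $U^{(c)}=S\oplus(U^{(c)}\cap V)$.

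Choose a basis of $V_{\le t+1}/V_{\le t}$ adapted to the images of the
$U^{(c)}$'s. If a basis vector first appears in the image of $U^{(c)}$, lift
it to $U^{(c)}\cap V$ and give it the height $c$. We use these vectors in
place of the basis vectors of $V_{t+1}$. Then, each $U^{(c)}$ is spanned by
the basis vectors of $U_{\le t+1}$ of height $\le c$. So, the new marked
basis is $(t+1)$-admissible.
\end{proof}

\subsection{A linear form}
\begin{prop}
\label{form}
There is a linear form $\eps:M\to k$ with $\eps d=0$ and $\eps(1)=1$, that
vanishes on all non-empty products of $y_j$'s formed with operations of
depth $0$.
\end{prop}

\begin{proof}
We use the weights given by an $\ell$-admissible basis. By Lemma
\ref{filtered}, $\delta$ raises weights by at least $1$ on all of $M$.
Consider the maps $\pi':M\to H$ and $d':H\to H$ of (\ref{perturbation}). The
first one does not lower weights and the second one raises them by at least
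$1$. Since $H$ lies in weights $\ge0$, we have $\eps_0d'=0$.

Put $\eps=\eps_0\pi'$. We have $\eps d=\eps_0d'\pi'=0$. We have $\eps(1)=1$,
since $h(1)=0$. Finally, $\eps$ vanishes in positive weights, in particular
on the products in the statement.
\end{proof}

\section{Applications to group actions}
\label{secappl}

\subsection{Equivariant cohomology and stabilizers}
\subsubsection{}
\begin{thm}
\label{ideal}
Let $E=(\BZ/p)^r$ act on a space $X$ whose mod $p$ cohomology is an exterior
algebra on $n\ge2$ generators of odd degree. Assume the action has $\ell$
layers and $p>2\ell(n+1)$. Let $I$ be the kernel of the canonical map
$k[y_1,\ldots,y_r]\to H_E^*(X)$.

Then, $I$ is contained in the radical of an ideal generated by $n$
homogeneous polynomials of positive degree. In particular,
$k[y_1,\ldots,y_r]/I$ has Krull dimension at least $r-n$.
\end{thm}

\begin{proof}
Let $f_1,\ldots,f_n$ be the polynomials of \S\ref{polynomials} and let
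$P\in I$. Write
$$P(y_1+a_1,\ldots,y_r+a_r)=\sum_\alpha P_\alpha\,y^\alpha,
\quad\text{with }P_\alpha\in R\text{ and }P_0=P(a_1,\ldots,a_r).$$
Fix an operation of depth $0$ in $\CP(2)$ that induces the product, and use
it to form products $y^{[\alpha]}\in M$ of the cycles $y_j$, with
$y^{[0]}=1$. Let $z=\sum_\alpha P_\alpha y^{[\alpha]}$, a cycle of $M_R$. By
Proposition \ref{model} (ii), the class of $\psi(z)$ in $H_E^*(X)\otimes R$
is the image of $P$, so it is zero. Since $\psi$ is a quasi-isomorphism, $z$
is a boundary.

Let $a\in k^r$ be a common zero of the $f_j$'s. The specialization of $z$ at
$a$ is again a boundary. Applying the linear form of Proposition \ref{form},
we obtain $P(a)=0$. The first assertion follows from the Nullstellensatz.
The second one follows from Krull's Theorem, as the $f_j$'s vanish at the
origin.
\end{proof}

\subsubsection{}
From now on, an {\em $E$-complex} is a finite dimensional $E$-CW-complex, or
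a finite CW-complex with a continuous action of $E$. Let $X$ be an
$E$-complex with $H^*(X)$ finite dimensional. Then, $H_E^*(X)$ is a finitely
generated $k[y_1,\ldots,y_r]$-module. By Quillen's Theorem
\cite[Theorem 7.7]{Qu}, its Krull dimension is the largest rank of the
stabilizer of a point of $X$. So, Theorem \ref{ideal} and \S\ref{layers} have
the following consequence.

\begin{thm}
\label{stabilizer}
Let $E=(\BZ/p)^r$ and let $X$ be an $E$-complex whose mod $p$ cohomology is
an exterior algebra on $n\ge2$ generators of odd degree. Assume that
$p>2n(n+1)$, or that the action has $\ell$ layers and $p>2\ell(n+1)$.

Then, some point of $X$ has a stabilizer of rank at least $r-n$. In
particular, if the action is free, then $r\le n$.
\end{thm}

\begin{cor}
Let $n\ge2$ and $p>2n(n+1)$. Let $X$ be a simply connected compact Lie group
of rank $n$, or a Stiefel manifold of $n$-frames in a complex or quaternionic
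vector space of any dimension. If $(\BZ/p)^r$ acts freely on $X$, then
$r\le n$.
\end{cor}

\begin{proof}
Since $p>5$, the mod $p$ cohomology of $X$ is an exterior algebra on $n$
generators of odd degree.
\end{proof}

\subsection{Products of spheres}
\subsubsection{}
Let us state the rank conjecture in the present language.

\begin{conj}
\label{rank}
Let $E=(\BZ/p)^r$ and let $X$ be a free $E$-complex that is homotopy
equivalent to a product of $n$ spheres of positive dimension. Then,
$r\le n$.
\end{conj}

The case $n=1$ is Smith's Theorem. For odd-dimensional spheres, the bound is
attained by products of linear actions.

\begin{thm}
\label{spheres}
Let $E=(\BZ/p)^r$ and let $X$ be an $E$-complex that is homotopy equivalent
to a product of $n\ge2$ odd-dimensional spheres. Let $\ell$ be the number of
distinct dimensions of those spheres and assume $p>2\ell(n+1)$. Then, some
point of $X$ has a stabilizer of rank at least $r-n$.

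In particular, Conjecture \ref{rank} holds for products of $n$
odd-dimensional spheres when $p>2n(n+1)$.
\end{thm}

\begin{proof}
The indecomposables of $H^*(X;\BZ)$ form a lattice of rank $n<p-1$. The
$p$-th cyclotomic polynomial is irreducible of degree $p-1$, so that lattice
has no automorphism of order $p$. Consequently, $E$ acts trivially on the
indecomposables of $H^*(X)$. The action has therefore $\ell$ layers, and
Theorem \ref{stabilizer} applies.
\end{proof}

\subsubsection{}
We end with the two cases that the method leaves open.

\begin{rem}
\label{small}
The number $\eta$ of \S\ref{secweights} is subject to two constraints. Lemma
\ref{negative} uses $\eta>(n+1)/p$, and the estimate for products of four odd
factors in Lemma \ref{filtered} uses $\ell\eta\le1/2$. When $p$ is small
compared with $n$, we do not know how to keep the cells of $J_V$ from
contributing further equations.
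\end{rem}

\begin{rem}
\label{even}
An even-dimensional sphere would add an even generator to the model. Unlike
the $y_j$'s, that generator need not be a cycle, and our weights give no
control on a linear term in its boundary. Hanke's Theorem does allow
even-dimensional spheres, and his condition $p>3\dim X$ can be weaker than
ours when the dimensions are small.
\end{rem}

\end{document}
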